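\documentclass[a4paper,11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\tI}{\tilde I}
\newcommand{\tJ}{\tilde J}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}

\title{On $C^*$-algebras with isomorphic stable coronas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show in ZFC that the corona of a separable stable $C^*$-algebra determines its sequence algebra, and hence its ultrapowers and its first-order theory. Under strict comparison it also determines the ${\rm II}_\infty$ factor of the trace. This is a partial answer to the stable case of a question of Sakai.
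\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of Brown, Douglas and Fillmore \cite{BDF}, the corona $\Q(I)=M(I)/I$ of a stable $C^*$-algebra has been the basic object of extension theory. How much it remembers about $I$ is an old problem. A question attributed to Sakai asks whether simple separable non-unital $C^*$-algebras with isomorphic coronas are isomorphic, see \cite[\S 4.4]{FGVV}. In the stable case the question makes sense without simplicity: for separable $A$ and $B$, does $\Q(A\otimes\K)\cong\Q(B\otimes\K)$ imply $A\otimes\K\cong B\otimes\K$? Vignati \cite{Vig} proved that forcing axioms make all isomorphisms between coronas of separable $C^*$-algebras topologically trivial, and asked whether two stable coronas can consistently be isomorphic without being trivially so. Under the continuum hypothesis even the Calkin algebra has non-trivial automorphisms \cite{PW}, and only isolated features of $A\otimes\K$ have been recovered from the corona in ZFC. Besides $K$-theory, these include absorption of strongly self-absorbing algebras \cite{Far23,FS} and, very recently, the sign of the Fredholm index for $A=\mathbb C$ \cite{Far26}.

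Our main result recovers the whole sequence algebra. We write
\[
\N(I)=\ell^\infty(M(I))/c_0(I)\quad\supset\quad I_\infty=\ell^\infty(I)/c_0(I).
\]

\begin{theorem}\label{thm:main}
Let $I$ and $J$ be non-zero separable stable $C^*$-algebras with $\Q(I)\cong\Q(J)$. There is an isomorphism $\beta\colon\N(I)\to\N(J)$ which is the identity on $\ell^\infty(\mathbb N)$, commutes with the shift, and maps $I_\infty$ onto $J_\infty$. In particular, $I^\U\cong J^\U$ and $M(I)^\U\cong M(J)^\U$ for every non-principal ultrafilter $\U$ on $\mathbb N$.
\end{theorem}

No set-theoretic hypothesis is used, and the algebras need not be simple, nuclear or exact. In terms of the model theory of $C^*$-algebras \cite{FHL}, the theorem shows that every axiomatizable property of $A\otimes\K$ is an invariant of its corona.

\begin{corollary}\label{cor:theory}
Let $A$ and $B$ be separable with $\Q(A\otimes\K)\cong\Q(B\otimes\K)$. Then $A\otimes\K$ and $B\otimes\K$ are elementarily equivalent, and so are their multiplier algebras. If $A$ is unital, then it is elementarily equivalent to $q(B\otimes\K)q$ for some projection $q\in B\otimes\K$.
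\end{corollary}

On the level of traces we can pass from elementary equivalence to isomorphism. Recall that $A$ has \emph{strict comparison} with respect to a tracial state $\tau$ if $d_\tau(a)<d_\tau(b)$ implies Cuntz subequivalence $a\precsim b$ for positive $a,b\in A\otimes\K$.

\begin{theorem}\label{thm:factor}
Let $A$ and $B$ be separable unital $C^*$-algebras with faithful tracial states $\tau_A$ and $\tau_B$, such that $\pi_{\tau_A}(A)''$ and $\pi_{\tau_B}(B)''$ are ${\rm II}_1$ factors. Assume that $A$ has strict comparison with respect to $\tau_A$. If $\Q(A\otimes\K)\cong\Q(B\otimes\K)$, then these two factors are stably isomorphic.
\end{theorem}

For example, let $G$ be a non-elementary torsion-free hyperbolic group. Then $C^*_r(G)$ has strict comparison by \cite{AGKP}. Hence, if $H$ is any countable ICC group such that $C^*_r(G)$ and $C^*_r(H)$ have isomorphic stable coronas, then $L(H)$ is an amplification of $L(G)$.

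These results fall short of settling the stable case of Sakai's question: we do not prove that $I\cong J$. Remark~\ref{rem:gap} isolates the missing step.

The proofs rest on Kazhdan's property (T). Sums of finite-dimensional representations of a Kazhdan group were introduced to extension theory by Wassermann \cite{Was}. The closest earlier work is that of Farah \cite{Far26}, from which we take two devices: correcting an isomorphism on a trivial extension, and taking partial traces over the irreducible blocks. Finitely many Kazhdan generators were used by Alekseev and Thom \cite{AT} to single out an ultraproduct inside a larger quotient and to carry it along an abstract isomorphism. We also need the absorption theorem of Elliott and Kucerovsky \cite{EK}, the hypertrace argument of Connes \cite{Con} in the form applied to Kazhdan groups by Kirchberg \cite{Kir}, and Gabe's intertwining through reparametrizations \cite{Gab}.

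The argument runs as follows. We let ${\rm SL}_3(\mathbb Z)$ act by a sum of inequivalent irreducible representations, and arrange that the given isomorphism fixes this action. The partial traces over the blocks define a conditional expectation from $\Q(I)$ onto $\N(I)$. Its definition refers to representatives in $M(I)$, over which we have no control. The main point is that its kernel can be described inside the corona, using only the order and finitely many group elements. So the isomorphism preserves the kernel, and the induced map on the ranges is a complete order isomorphism, hence multiplicative. For Theorem~\ref{thm:factor} we cut the $n$-th block down to a corner of trace one. These corners can be permuted arbitrarily, which forces the resulting approximate isomorphisms of factors to converge up to conjugacy.

\section{Coronas of stable $C^*$-algebras}

\subsection{Sequence algebras and ultrapowers}

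Throughout, $I$ and $J$ are non-zero, separable and stable, and $\dot T\in\Q(I)$ is the class of $T\in M(I)$. The shift on $\N(I)$ is $s((x_n)_n)=(x_{n+1})_n$. The algebra $\ell^\infty(\mathbb N)$ embeds in the center of $\N(I)$. If $p_n$ is the characteristic function of $\{n\}$, then $p_nx=0$ means that $x_n\in I$. Hence
\begin{equation}\label{eq:ideal}
I_\infty=\{x\in\N(I)\mid p_nx=0\text{ for all }n\}.
\end{equation}
The ultrapower $M(I)^\U$ is the quotient of $\N(I)$ by the closed ideal generated by the characteristic functions of the sets outside $\U$, and $I^\U$ is the image of $I_\infty$.

By stability, for $k\in I$ and $\eps>0$ there is an isometry $W\in M(I)$ with $\|W^*kW\|<\eps$.

\begin{lemma}\label{lem:center}
No non-zero element of $I_\infty$ is central in $\N(I)$.
\end{lemma}
\begin{proof}
Let $z=(z_n)_n\in I_\infty$ be central. Choose isometries $W_n\in M(I)$ with $\|W_n^*z_nW_n\|\to0$ and put $W=(W_n)_n$. Then $z=W^*Wz=W^*zW=0$.
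\end{proof}

\subsection{Absorbing extensions}

Let $C$ be a separable unital $C^*$-algebra. The sum of two unital homomorphisms $\psi_1,\psi_2\colon C\to\Q(J)$ is $\psi_1\oplus\psi_2=\Ad w_1\circ\psi_1+\Ad w_2\circ\psi_2$, where $w_1,w_2\in\Q(J)$ are isometries with $w_1w_1^*+w_2w_2^*=1$. We write $\sim$ for conjugacy by a unitary of the corona. Up to $\sim$, the sum is commutative and independent of $w_1,w_2$. It is therefore respected by isomorphisms of coronas.

An injective $\psi\colon C\to\Q(J)$ is \emph{purely large} if, for every $y\in M(J)\setminus J$ with $\dot y\in\psi(C)$, the algebra $\overline{yJy^*}$ contains a stable subalgebra which is full in $J$. A homomorphism $\rho\colon C\to M(J)$ is \emph{weakly nuclear} if $c\mapsto b^*\rho(c)b$ is nuclear for all $b\in J$.

\begin{theorem}[Elliott--Kucerovsky {\cite[Theorem 6]{EK}}]\label{thm:EK}
If $\psi\colon C\to\Q(J)$ is unital and purely large, and $\rho\colon C\to M(J)$ is unital and weakly nuclear, then $\psi\oplus\dot\rho\sim\psi$.
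\end{theorem}

Let $H$ be a separable Hilbert space and put $\tI=I\otimes\K(H)\cong I$. For a separable unital subalgebra $C\subset B(H)$, let $\iota_I\colon C\to\Q(\tI)$ send $c$ to the class of $1\otimes c$.

\begin{lemma}\label{lem:normalize}
Every isomorphism $\alpha\colon\Q(\tI)\to\Q(\tJ)$ satisfies $\alpha\circ\iota_I\sim\iota_J$.
\end{lemma}
\begin{proof}
Let $c\in C$ be positive and non-zero, and let $e$ be a rank one projection with $ece\neq0$. Since $I$ is stable, $1\otimes e$ is the range projection of an isometry in $M(\tI)$. Thus $x^*\iota_I(c)x=1$ for some $x\in\Q(\tI)$. The homomorphism $\psi=\alpha\circ\iota_I$ inherits this property, and in particular it is injective.

We check that $\psi$ is purely large. Let $y\in M(\tJ)\setminus\tJ$ with $\dot y\in\psi(C)$, and put $a=yy^*$. There is $X\in M(\tJ)$ with $X^*aX=1+k$, $k\in\tJ$. Choose an isometry $W$ with $\|W^*kW\|<1$. Then $b=W^*X^*aXW$ is invertible and $U=a^{1/2}XWb^{-1/2}$ is an isometry. The algebra $U\tJ U^*$ is stable, full, and contained in $\overline{y\tJ y^*}$.

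The map $c\mapsto1\otimes c$ is weakly nuclear, as one sees by compressing to finite-dimensional subspaces of $H$. Theorem~\ref{thm:EK} gives $\psi\oplus\iota_J\sim\psi$. By symmetry, $(\alpha^{-1}\circ\iota_J)\oplus\iota_I\sim\alpha^{-1}\circ\iota_J$. Applying $\alpha$, we get $\iota_J\oplus\psi\sim\iota_J$, and so $\psi\sim\iota_J$.
\end{proof}

\section{Averaging over a Kazhdan group}

\subsection{A conditional expectation}

Let $\Gamma={\rm SL}_3(\mathbb Z)$. By property (T), see \cite{BHV}, there are a finite set $F\subset\Gamma$ and $\kappa>0$ such that every vector $\xi$ in a unitary representation of $\Gamma$ satisfies
\begin{equation}\label{eq:T}
\|\xi-\eta\|\le\kappa^{-1}\max_{g\in F}\|g\xi-\xi\|,
\end{equation}
where $\eta$ is the projection of $\xi$ onto the invariant vectors.

Let $\ell_n$ be the $n$-th prime, and let $\pi_n$ be the representation of $\Gamma$ on the space $H_n$ of functions with sum zero on the projective plane over $\mathbb F_{\ell_n}$. It is irreducible because the action is doubly transitive. Its dimension $d_n=\ell_n^2+\ell_n$ satisfies $d_n<d_{n+1}\le4d_n$ by Bertrand's postulate. From now on $H=\bigoplus_nH_n$. We put $u_g=\bigoplus_n\pi_n(g)$, denote by $p_n$ the projection onto $H_n$, and fix an isometry $V\in B(H)$ with $VH_n\subset H_{n+1}$ for all $n$. The same letters denote the corresponding elements of $M(\tI)$ and $\Q(\tI)$.

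We embed $\ell^\infty(M(I))$ in $M(\tI)$ by $(x_n)_n\mapsto\sum_nx_n\otimes p_n$. Its intersection with $\tI$ is $c_0(I)$, so that $\N(I)\subset\Q(\tI)$. The two meanings of $p_n$ agree under this embedding. With $\tr_n$ the normalized trace on $B(H_n)$, put
\[
E_n(T)=({\rm id}\otimes\tr_n)(p_nTp_n)\in M(I),\qquad E(T)=\sum_nE_n(T)\otimes p_n .
\]
Then $E$ is a conditional expectation from $M(\tI)$ onto $\ell^\infty(M(I))$ which maps $\tI$ into $c_0(I)$. It descends to a conditional expectation
\[
E=E_I\colon\Q(\tI)\to\N(I).
\]

Clearly $E\circ\Ad u_g=E$. Let $L$ be the closure of $\{u_g\mid g\in\Gamma\}$ in the compact group $\prod_nU(H_n)$. For $X\in\tI$ the map $u\mapsto uXu^*$ is norm continuous on $L$. As the $\pi_n$ are irreducible and inequivalent, the Schur orthogonality relations give
\begin{equation}\label{eq:haar}
E(X)=\int_LuXu^*\,du,\qquad X\in\tI .
\end{equation}
Finally, for $x\in\N(I)$ and positive $Y\in M(\tI)$ we have
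\begin{equation}\label{eq:V}
V^*xV=s(x),\qquad E_n(V^*YV)\le\frac{d_{n+1}}{d_n}E_{n+1}(Y)\le4E_{n+1}(Y).
\end{equation}

\subsection{The kernel of the expectation}

For a family $y=(y_g)_{g\in F}$ of self-adjoint elements we write
\[
\partial y=\sum_{g\in F}(y_g-u_gy_gu_g^*).
\]
We first work in the ideal $\tI$. What matters in the next lemma is that the bound $R$ does not depend on $X$.

\begin{lemma}\label{lem:compact}
Let $\eps>0$ and $R=1/(\eps\kappa^2)$. For every self-adjoint contraction $X\in\tI$ with $E(X)=0$, there are self-adjoint $Y_g\in\tI$, $g\in F$, of norm at most $R$ such that $X\le2\eps+\partial Y$.
\end{lemma}
\begin{proof}
Let $\varphi$ be a positive functional on $\tI$ of norm at most one, and put
\[
\delta(\varphi)=\sum_{g\in F}\|\varphi-\varphi\circ\Ad u_g\|.
\]
Represent $\tI^{**}\supset M(\tI)$ in standard form, with conjugation $\mathcal J$, and let $\Gamma$ act by the unitaries $u_g\mathcal Ju_g\mathcal J$. If $\xi$ is the vector in the positive cone representing $\varphi$, then $g\xi$ is the one representing $\varphi\circ\Ad u_g^*$. The Araki--Powers--St\o rmer inequality \cite[Lemma 2.10]{Haa} gives $\|g\xi-\xi\|^2\le\delta(\varphi)$ for $g\in F$. Let $\eta$ be as in \eqref{eq:T}. The vector functional of $\eta$ is $\Gamma$-invariant, so it vanishes on $X$ by \eqref{eq:haar}. Therefore
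\[
\varphi(X)\le2\|\xi-\eta\|\le2\kappa^{-1}\delta(\varphi)^{1/2}\le\eps+R\,\delta(\varphi).
\]
As $Y$ ranges over the convex set of families of self-adjoint elements of $\tI$ of norm at most $R$, this says that
\[
\inf_Y\varphi(X-\partial Y)=\varphi(X)-R\,\delta(\varphi)\le\eps .
\]
The functionals $\varphi$ form a weak$^*$ compact convex set. The expression $\varphi(X-\partial Y)$ is affine in each variable and continuous in $\varphi$. By the minimax theorem \cite{Fan}, $\inf_Y\max_\varphi\varphi(X-\partial Y)\le\eps$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prp:kernel}
A self-adjoint element $x\in\Q(\tI)$ satisfies $E(x)=0$ if and only if for every $\eps>0$ there are families $y^+$ and $y^-$ of self-adjoint elements of $\Q(\tI)$ with $\pm x\le\eps+\partial y^\pm$.
\end{proposition}
\begin{proof}
The condition is sufficient, since $E$ is unital and positive and $E(\partial y)=0$.

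Conversely, assume that $E(x)=0$. Take a self-adjoint lift $X$ of $x$ and subtract $E(X)\in c_0(I)$, so that $E(X)=0$. After scaling, $\|X\|\le1$. A quasicentral approximate unit \cite{Arv} provides positive elements $f_k\in\tI$ with $\sum_kf_k^2=1$ strictly, such that
\[
\sum_k\|[f_k,X]\|<\infty,\qquad\sum_k\|[f_k,u_g]\|<\infty\quad(g\in F).
\]
The formula $(Z_k)_k\mapsto\sum_kf_kZ_kf_k$ defines a unital positive map from $\ell^\infty(M(\tI))$ to $M(\tI)$.

The subalgebra $c_0(I)$ contains an approximate unit for $\tI$. Hence there are positive contractions $e_k\in c_0(I)$ such that $X_k=e_kXe_k$ satisfies $\|f_k(X-X_k)f_k\|\le2^{-k}$. We have $X_k\in\tI$ and $E(X_k)=e_kE(X)e_k=0$. Lemma~\ref{lem:compact} gives families $Y^{(k)}$, bounded by $R$, with $X_k\le2\eps+\partial Y^{(k)}$. Put $Y_g=\sum_kf_kY^{(k)}_gf_k$. Writing $\equiv$ for equality modulo $\tI$, we obtain
\[
X\equiv\sum_kf_kX_kf_k\le2\eps+\sum_kf_k(\partial Y^{(k)})f_k\equiv2\eps+\partial Y .
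\]
Indeed, in both congruences the difference is an absolutely convergent series in $\tI$. Thus $x\le2\eps+\partial\dot Y$. The same argument applies to $-x$.
\end{proof}

\section{Traces on sequence algebras}

The results of this section are only needed for Theorem~\ref{thm:factor}.

\subsection{Rank functions}

Let $A$ and $B$ be as in Theorem~\ref{thm:factor}, and put $I=A\otimes\K$ and $J=B\otimes\K$. We regard $M(I)$ as a subalgebra of the ${\rm II}_\infty$ factor $\M_A=\pi_{\tau_A}(A)''\,\bar\otimes\,B(\ell^2)$, and similarly $M(J)\subset\M_B$. Both traces are denoted by $\Tr$. For positive $a$, let $\rk(a)$ be the trace of its support projection. If $a$ lies in $I$ or $J$ and $\eps>0$, then $\rk((a-\eps)_+)$ is finite.

\begin{proposition}\label{prp:rank}
Let $\beta\colon\N(I)\to\N(J)$ be an isomorphism which is the identity on $\ell^\infty(\mathbb N)$. There are non-zero finite projections $f_n\in\M_A$ and $f_n'\in\M_B$ such that $d_n\Tr(f_n)\to1$ and
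\[
\frac{\Tr(f_nx_n)}{\Tr(f_n)}-\frac{\Tr(f_n'x_n')}{\Tr(f_n')}\longrightarrow0\quad\text{whenever }\beta((x_n)_n)=(x_n')_n .
\]
\end{proposition}
\begin{proof}
By \eqref{eq:ideal}, $\beta$ maps $I_\infty$ onto $J_\infty$. It induces isomorphisms of the ultrapowers, which we also denote by $\beta$.

Use Kaplansky's density theorem to approximate a projection of trace $1/d_n$ by a positive contraction $h_n\in A\subset I$, so closely that
\[
d_n\rk((h_n-t)_+)\to1\qquad\text{for all }0<t<1.
\]
Put $h=(h_n)_n$ and represent $h'=\beta(h)$ by positive contractions $h_n'\in J$. Since $h$ has norm one in every ultrapower, $\|h'_n\|\to1$. Let $f_n$ and $f_n'$ be the spectral projections of $h_n$ and $h_n'$ for the interval $(1/2,1]$, and let $\lambda_n$ and $\lambda_n'$ be their traces. Changing finitely many terms, we may assume that they are non-zero.

Fix a non-principal ultrafilter $\U$. For a positive matrix $x=(x_n)_n$ over $I^\U$, put
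\[
r(x)=\sup_{\eps>0}\ \lim_{n\to\U}\frac{\rk((x_n-\eps)_+)}{\lambda_n}\in[0,\infty].
\]
Define $r'$ on $J^\U$ in the same way, using $\lambda_n'$. These functions are additive on direct sums. By the usual properties of Cuntz comparison \cite[\S 2]{Ror}, they are independent of the positive representatives and monotone for $\precsim$.

We claim that $r(x)<r(y)$ implies $x\precsim y$. Choose $\delta>0$ with $r(x)<\lim_\U\rk((y_n-\delta)_+)/\lambda_n$, and let $\eps>0$. Strict comparison gives $(x_n-\eps)_+\precsim(y_n-\delta)_+$ for $\U$-almost all $n$. So there are elements $w_n=(y_n-\delta)_+^{1/2}v_n$ with $\|w_n^*w_n-x_n\|\le2\eps$. The sequence $w=(w_n)_n$ is bounded and $w^*w\le\delta^{-1}w^*yw$. Hence $w^*w\precsim y$, and letting $\eps\to0$ proves the claim.

Applying the claim to direct sums, we get for all positive integers $k,l$ that
\begin{equation}\label{eq:order}
k\,r(x)<l\,r(y)\quad\Longrightarrow\quad k\,r'(\beta(x))\le l\,r'(\beta(y)).
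\end{equation}
Now $r((h-t)_+)=1$ for $0\le t<1$. By \eqref{eq:order}, the number $r'((h'-t)_+)$ is independent of $t\in[0,1)$. It is at least one for $t<1/2$ and at most one for $t\ge1/2$, so it equals one. This has two consequences. First, comparison with $h$ in \eqref{eq:order} shows that $r'\circ\beta=r$. Second, $\lim_\U\rk((h_n'-t)_+)/\lambda_n'=1$ for all $0<t<1$.

If $y\in I^\U$ is positive and $\lim_\U\rk(y_n)/\lambda_n<\infty$, then passing to the limit of the spectral distributions gives
\[
\lim_{n\to\U}\frac{\Tr(y_n)}{\lambda_n}=\int_0^\infty r((y-t)_+)\,dt,
\]
and likewise in $J^\U$. Let $g\colon[0,1]\to[0,1]$ be continuous, equal to $0$ on $[0,1/4]$ and to $1$ on $[3/4,1]$. Along $\U$, the trace norms of $g(h_n)^2-f_n$ and $g(h_n')^2-f_n'$ are $o(\lambda_n)$ and $o(\lambda'_n)$, respectively. For positive $x\in\N(I)$ we apply the last formula to $y=g(h)xg(h)$ and to $\beta(y)=g(h')\beta(x)g(h')$. Since $r'\circ\beta=r$, we obtain
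\[
\lim_{n\to\U}\frac{\Tr(f_nx_n)}{\lambda_n}=\lim_{n\to\U}\frac{\Tr(f_n'x_n')}{\lambda_n'} .
\]
The projections $f_n$ and $f_n'$ do not depend on $\U$, so the proposition follows.
\end{proof}

\subsection{Permutations of the index set}

For a ${\rm II}_1$ factor $P$, let $P^\infty$ be the quotient of $\ell^\infty(P)$ by the sequences that tend to zero in the $2$-norm. It contains $P$ as the constant sequences, and its unitaries lift to sequences of unitaries. A permutation $\sigma$ of $\mathbb N$ acts on it by $(\sigma^*x)_n=x_{\sigma(n)}$.

We will use twice that a sequence $(b_n)_n$ in a pseudometric space is Cauchy if ${\rm dist}(b_n,b_{\sigma(n)})\to0$ for every permutation $\sigma$. Indeed, otherwise let $\sigma$ exchange infinitely many disjoint pairs of indices that violate the Cauchy condition. The following is a tracial version of Gabe's argument in \cite[\S 4]{Gab}.

\begin{proposition}\label{prp:perm}
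Let $P$ and $R$ be ${\rm II}_1$ factors with separable predual, and let $\theta\colon P^\infty\to R^\infty$ be an isomorphism with $\tau(x_n)-\tau(\theta(x)_n)\to0$ for all $x$. Assume that for every permutation $\sigma$ there is a unitary $u\in R^\infty$ with $\theta\circ\sigma^*=\Ad u^*\circ\sigma^*\circ\theta$. Then $P\cong R$.
\end{proposition}
\begin{proof}
Let $(a_j)_j$ be $2$-norm dense in the unit ball of $P$, and represent $\theta(a_j)$ by contractions $(b_{j,n})_n$. Sequences of contractions in $R$ form a complete space for the metric $\sum_j2^{-j}\|b_j-c_j\|_2$. The unitary group of $R$ acts on it isometrically by conjugation. Let $b_n=(b_{j,n})_j$. Since $\sigma^*a_j=a_j$, the distance between the orbits of $b_n$ and $b_{\sigma(n)}$ tends to zero for every $\sigma$. Thus the orbits form a Cauchy sequence. Conjugating successively along a rapidly Cauchy subsequence produces a limit point. Hence there are unitaries $w_n$ such that $w_nb_nw_n^*$ converges.

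It follows that $\Ad w\circ\theta$ maps each $a_j$ into $R$. As $\theta$ preserves $\limsup_n\|x_n\|_2$, it maps $P$ into $R$. So $\theta|_P$ is unitarily conjugate to a trace-preserving homomorphism $\phi\colon P\to R$. In the same way $\theta^{-1}|_R$ is conjugate to some $\psi\colon R\to P$. Then $\psi\circ\phi$ is conjugate in $P^\infty$ to the identity of $P$, so it is approximately inner for the $2$-norm. The same holds for $\phi\circ\psi$.

We finish with Elliott's intertwining argument. Choose alternately unitary conjugates $\phi_k$ of $\phi$ and $\psi_k$ of $\psi$ such that $\psi_k\circ\phi_k$ and $\phi_{k+1}\circ\psi_k$ move the elements of given finite sets by less than $2^{-k}$. Let these sets increase, have dense union in the unit balls, and contain the images of the earlier sets under the maps already chosen. Then $\phi_k$ and $\psi_k$ converge pointwise in the $2$-norm to mutually inverse isomorphisms.
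\end{proof}

\section{The main theorems}

\subsection{Isomorphisms of sequence algebras}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $I$ and $J$ are stable, there is an isomorphism $\alpha\colon\Q(\tI)\to\Q(\tJ)$. Apply Lemma~\ref{lem:normalize} to the algebra generated by $V$, the $u_g$ and the $p_n$. After composing $\alpha$ with an inner automorphism, we may assume that
\[
\alpha(u_g)=u_g,\qquad\alpha(p_n)=p_n,\qquad\alpha(V)=V .
\]
By Proposition~\ref{prp:kernel}, $\alpha$ maps $\ker E_I$ onto $\ker E_J$. Define unital completely positive maps
\[
\beta=E_J\circ\alpha|_{\N(I)},\qquad\gamma=E_I\circ\alpha^{-1}|_{\N(J)} .
\]
As $x-E_I(x)\in\ker E_I$ for all $x\in\Q(\tI)$, and symmetrically for $J$, we have
\begin{equation}\label{eq:beta}
E_J\circ\alpha=\beta\circ E_I,\qquad E_I\circ\alpha^{-1}=\gamma\circ E_J .
\end{equation}
Hence $\beta$ and $\gamma$ are mutually inverse. The Schwarz inequality gives
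\[
x^*x=\gamma(\beta(x^*x))\ge\gamma(\beta(x)^*\beta(x))\ge x^*x,\qquad x\in\N(I).
\]
Since $\gamma$ is injective, $\beta(x^*x)=\beta(x)^*\beta(x)$. Thus $\beta$ is an isomorphism of $C^*$-algebras.

We have $\beta(p_n)=p_n$, so $\beta(I_\infty)=J_\infty$ by \eqref{eq:ideal}. For $\lambda\in\ell^\infty(\mathbb N)$, the element $\beta(\lambda)-\lambda$ is central and is annihilated by every $p_n$. It vanishes by \eqref{eq:ideal} and Lemma~\ref{lem:center}. Therefore $\beta$ is the identity on $\ell^\infty(\mathbb N)$, and it induces the asserted isomorphisms of ultrapowers.

It remains to treat the shift. Let $x\in\N(I)$ and $y=\alpha(x)-\beta(x)$. Then
\[
E_J(y^*y)=\beta(x^*x)-\beta(x)^*\beta(x)=0 .
\]
By \eqref{eq:V} we get $E_J(V^*y^*yV)=0$, and the Schwarz inequality gives $E_J(V^*yV)=0$. Consequently,
\[
\beta(s(x))=E_J(V^*\alpha(x)V)=V^*\beta(x)V=s(\beta(x)).\qedhere
\]
\end{proof}

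\begin{proof}[Proof of Corollary~\ref{cor:theory}]
The first assertion follows from \L o\'s's theorem. Let $A$ be unital, and let $e\in I_\infty$ be the constant sequence $1_A\otimes e_{11}$. Represent $\beta(e)$ by projections $q_n\in J=B\otimes\K$. Since $s(e)=e$, we have $\|q_n-q_{n+1}\|\to0$. So all but finitely many $q_n$ are unitarily equivalent in $M(J)$ to a single projection $q$. Hence $A^\U=eI^\U e\cong(qJq)^\U$.
\end{proof}

\subsection{Isomorphisms of factors}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
We keep $\alpha$ and $\beta$ from the previous proof, and take $f_n$ and $f_n'$ from Proposition~\ref{prp:rank}. Equip $\tilde\M_A=\M_A\,\bar\otimes\,B(H)$ and $\tilde\M_B=\M_B\,\bar\otimes\,B(H)$ with the product traces, using the unnormalized trace on $B(H)$. Consider the projections and normal states
\[
z_n=f_n\otimes p_n,\quad z_n'=f_n'\otimes p_n,\quad\varphi_n=\frac{\Tr(z_n\,\cdot\,)}{\Tr(z_n)},\quad\varphi_n'=\frac{\Tr(z_n'\,\cdot\,)}{\Tr(z_n')} .
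\]
For $T\in M(\tI)$, the symbol $T'$ will denote a lift of $\alpha(\dot T)$. We have $\varphi_n(T)=\Tr(f_nE_n(T))/\Tr(f_n)$, and similarly for $\varphi_n'$. Hence \eqref{eq:beta} and Proposition~\ref{prp:rank} give
\begin{equation}\label{eq:star}
\varphi_n(T)-\varphi_n'(T')\to0\qquad\text{for all }T\in M(\tI).
\end{equation}
From here on we only use \eqref{eq:star} and the inequalities $z_n,z_n'\le p_n$. The latter imply that $\varphi_n\to0$ pointwise on $\tI$ and $\varphi_n'\to0$ pointwise on $\tJ$. Since $\Tr(z_n)\to1$, we may enlarge or shrink $z_n$ inside $p_n$ and assume that $\Tr(z_n)=1$.

\medskip
\emph{Claim.} Let $\sigma$ be a permutation of $\mathbb N$ and $T\in M(\tI)$. Then
\[
\varphi_n\big(T^*(1-z_{\sigma(n)})T\big)\to0\quad\Longrightarrow\quad\varphi_n'\big(T'^*(1-z'_{\sigma(n)})T'\big)\to0 .
\]

Suppose that the right-hand expression is at least $\eps>0$ for infinitely many $n$. We choose $n_1<n_2<\cdots$ among these indices, together with positive contractions $y_k\in p_{m_k}\tJ p_{m_k}$, where $m_k=\sigma(n_k)$, such that
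\begin{enumerate}
\item $\varphi'_{m_k}(1-y_k)<1/k$,
\item $\varphi'_{n_k}(T'^*y_kT')<\varphi'_{n_k}(T'^*z'_{m_k}T')+\eps/4$,
\item $\varphi'_{n_k}(T'^*y_lT')<2^{-l}\eps/4$ for all $l\neq k$.
\end{enumerate}
This can be done inductively. For $l<k$, condition (3) holds once $n_k$ is large, because $T'^*y_lT'\in\tJ$. For $l>k$ it holds once $n_l$ is large, because $y_l\le p_{m_l}$ and $\varphi'_{n_k}$ is normal. Given $n_k$, we get (1) and (2) by approximating $z'_{m_k}$ strongly, using Kaplansky's density theorem.

The element $Y'=1-\sum_ky_k$ is a positive contraction in $M(\tJ)$ with
\[
\varphi'_{m_k}(Y')\to0,\qquad\varphi'_{n_k}(T'^*Y'T')\ge\eps/2 .
\]
Let $Y$ be a positive contraction lifting $\alpha^{-1}(\dot Y')$. By \eqref{eq:star}, $\varphi_{m_k}(Y)\to0$. Therefore
\[
\varphi_{n_k}(T^*YT)^{1/2}=\|Y^{1/2}Tz_{n_k}\|_2\le\|T\|\,\|Y^{1/2}z_{m_k}\|_2+\|(1-z_{m_k})Tz_{n_k}\|_2\to0 .
\]
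This contradicts \eqref{eq:star} for $T^*YT$, and proves the claim.

\medskip
Let $a_n\in z_{\sigma(n)}\tilde\M_Az_n$ be contractions. Approximate $a_n$ in the strong$^*$ topology by a contraction in $p_{\sigma(n)}\tI p_n$, and form the strictly convergent sum of these approximants. This yields a contraction $T\in M(\tI)$ with
\begin{equation}\label{eq:lift}
\|Tz_n-a_n\|_2\to0,\qquad\|z_{\sigma(n)}T-a_n\|_2\to0 .
\end{equation}
Fix a projection $e\in\tilde\M_A$ of trace one, and partial isometries $v_n$ with $v_n^*v_n=e$ and $v_nv_n^*=z_n$. Let $T_\sigma$ be obtained from \eqref{eq:lift} with $a_n=v_{\sigma(n)}v_n^*$, and choose $T_\sigma'$ contractive. We have $\varphi_n(T_\sigma^*T_\sigma)\to1$. Writing $t_n=\Tr(z_n')$, we get from \eqref{eq:star} and the claim that
\begin{equation}\label{eq:link}
t_n^{-1}\|z'_{\sigma(n)}T'_\sigma z_n'\|_2^2\to1,\qquad t_n^{-1}\|(1-z'_{\sigma(n)})T'_\sigma z_n'\|_2^2\to0 .
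\end{equation}
The first relation shows that $\liminf_nt_{\sigma(n)}/t_n\ge1$. Applying this to $\sigma^{-1}$ as well, we get $t_{\sigma(n)}/t_n\to1$ for every $\sigma$. Hence $(\log t_n)_n$ is Cauchy, and $t_n\to t$ for some $0<t<\infty$.

We may now also assume that $\Tr(z_n')=t$ for all $n$. Then the proof of the claim and the construction \eqref{eq:lift} apply with the two sides exchanged. Fix a projection $e'\in\tilde\M_B$ of trace $t$, and partial isometries $v_n'$ with $v_n'^*v_n'=e'$ and $v_n'v_n'^*=z_n'$. Put $P=e\tilde\M_Ae$ and $R=e'\tilde\M_Be'$.

Consider the $C^*$-algebra and the homomorphism
\[
\mathcal A=\{T\in M(\tI)\mid\|[T,z_n]\|_2\to0\},\qquad\Lambda\colon\mathcal A\to P^\infty,\quad\Lambda(T)=(v_n^*Tv_n)_n .
\]
The map $\Lambda$ is surjective by \eqref{eq:lift}. Its kernel consists of the $T\in\mathcal A$ with $\varphi_n(T^*T)\to0$, and contains $\tI$. Define $\mathcal B\subset M(\tJ)$ and $\Lambda'\colon\mathcal B\to R^\infty$ in the same way. The claim for $\sigma={\rm id}$, applied to $T$ and $T^*$ in both directions, shows that $\alpha(\mathcal A/\tI)=\mathcal B/\tJ$. By \eqref{eq:star}, the two kernels correspond to each other. So we obtain an isomorphism
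\[
\theta\colon P^\infty\to R^\infty,\qquad\theta(\Lambda(T))=\Lambda'(T'),
\]
and \eqref{eq:star} says that it satisfies the trace condition of Proposition~\ref{prp:perm}.

Let $\sigma$ be a permutation. By \eqref{eq:link}, the contractions $v'^*_{\sigma(n)}T'_\sigma v_n'$ define a unitary $u\in R^\infty$. For $X\in\mathcal A$ we have $T_\sigma^*XT_\sigma\in\mathcal A$, and \eqref{eq:lift} and \eqref{eq:link} give
\[
\Lambda(T_\sigma^*XT_\sigma)=\sigma^*\Lambda(X),\qquad\Lambda'(T_\sigma'^*X'T'_\sigma)=u^*\big(\sigma^*\Lambda'(X')\big)u .
\]
Thus $\theta\circ\sigma^*=\Ad u^*\circ\sigma^*\circ\theta$, and Proposition~\ref{prp:perm} yields $P\cong R$. Since $P\cong\pi_{\tau_A}(A)''$ and $R$ is an amplification of $\pi_{\tau_B}(B)''$, the proof is complete.
\end{proof}

\begin{remark}\label{rem:gap}
Suppose that the isomorphism $\beta$ of Theorem~\ref{thm:main} commutes with all permutations of $\mathbb N$ up to inner automorphisms. Then the proof of Proposition~\ref{prp:perm}, carried out in the operator norm, gives $I\cong J$. We only obtain the shift, because comparing the $m$-th and the $n$-th block as in \eqref{eq:V} costs the ratio of their dimensions. In the tracial setting, corners of trace $1/d_n$ compensate for this loss. We do not know of a substitute for the operator norm.
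\end{remark}

\end{document}
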